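# Quasi-isometric rigidity of free Burnside groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quasi-isometry of a free Burnside group of sufficiently large odd exponent is at bounded distance from an automorphism. Such a group is not quasi-isometric to any other free Burnside group, and every finitely generated group quasi-isometric to it is virtually isomorphic to it. These results follow from a rigidity theorem for quasi-isometric embeddings.

## 1. Introduction

Let $B(r,N)$ be the free Burnside group of rank $r$ and exponent $N$, with its standard word metric.

**Previous results.** Osin and Rybak [OR] constructed continuum many quasi-isometry classes of groups of finite exponent. They also proved that all the groups $B(r,N)$ with $N$ large and odd have the same Dehn spectrum. They asked when two free Burnside groups of large exponent are quasi-isometric, and in particular whether this can happen with one exponent even and the other odd. Cost and the first $\ell^2$-Betti number also fail to distinguish the groups of large odd exponent [DS, FK]. To my knowledge, no two infinite free Burnside groups were known to be non-quasi-isometric.

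An *$L$-embedding* is a map $f$ with $L^{-1}d(x,y)-L\le d(fx,fy)\le Ld(x,y)+L$.

**Theorem A.** *There is $N_0$ with the following property. Let $r,r'\ge2$, let $N_0\le N\le M$ be odd, and let $f:B(r,N)\to B(r',M)$ be an $L$-embedding. Then $N=M$, and there are an injective homomorphism $\phi$ and an element $c$ such that*
$$d\big(f(x),\,c\,\phi(x)\big)\le D\quad\text{for all }x.$$
*The constant $D$ depends only on $L$ and the two groups.*

**Corollary B.** *Let $H=B(r',M)$, with $r'\ge2$ and $M\ge N_0$ odd.*

1. *The natural map $\operatorname{Aut}(H)\to\operatorname{QI}(H)$ is an isomorphism. Every isomorphism between finite-index subgroups of $H$ extends to an automorphism.*
2. *If a finitely generated group $\Gamma$ is quasi-isometric to $H$, there is a homomorphism $\Gamma\to\operatorname{Aut}(H)$ with finite kernel whose image is commensurable with $\operatorname{Inn}(H)\cong H$.*
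3. *For arbitrary positive integers $r,N$, the group $B(r,N)$ is quasi-isometric to $H$ if and only if $(r,N)=(r',M)$.*

Part 3 solves the problem of Osin and Rybak whenever at least one exponent is odd, and so answers their even-versus-odd question. The case of two even exponents is not treated here, and I do not estimate $N_0$.

**Outline.** Sections 2 and 3 give criteria for a short loop in an asymptotic cone to be a single relator. Section 4 finds a large ball on which $f$ stretches all radial geodesics maximally, and Section 5 shows that random such geodesics have generic images. Maximality bounds the length of the image of a relator, so the criteria apply and $f$ preserves periodicity. Section 6 converts this into a homomorphism and propagates it over the whole group.

The pigeonhole argument in Section 4 is the differentiation argument for Laakso graphs [LP], related to coarse differentiation [EFW]. Embedding Burnside groups by aperiodic small cancellation words is a known device; see [So]. Lemma 2.2 is a variant of the quadrilateral argument in [OR].

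## 2. Diagrams

Write $G=B(r,N)$ and $H=B(r',M)$. Fix a sufficiently small absolute constant $\tau>0$, and put
$$\mu=\tau^2,\qquad \kappa=\tau^6.$$
Constants implicit in $O(\tau)$ are absolute. We take all of Ol'shanskii's parameters, including $\varepsilon$, $\zeta$ and $1/N_0$, smaller than $\kappa^2$, and assume $\varepsilon N_0>1001$. This is allowed by his lowest parameter principle [O, §15.1]. We ignore rounding of lengths to integers.

We use the graded presentation of [O, §18], whose relators are the words $A^M$ with $A$ a *period*. A *circle* $C$ is a loop in the Cayley graph labelled by a relator. Its *rotation* is the element of order $M$ that shifts it by one period. We write $|\cdot|$ for length or perimeter. A path in a graph or diagram is *straight* if every subpath has length at most $1+\kappa$ times the distance between its endpoints.

Diagrams are reduced disc diagrams, and "cell" means a cell of positive rank. We use $0$-refinement freely. A contiguity subdiagram of a cell $\Pi$ to a section $q$ of the contour is bounded by an arc of $\Pi$, an arc of $q$ and two *side arcs*. Its *degree* is the length of the first arc divided by $|\Pi|$.

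We use the following facts from [O]. The results of its Chapter 5 apply by its Lemma 19.4. Most are restated in [OO] and [GGO].

**(O1)** (Corollary 16.1.) If a diagram has a cell and its contour is divided into at most four sections, then some cell has disjoint contiguity subdiagrams to the sections, at most one for each, of total degree greater than $1-\kappa^2$.

**(O2)** (Lemmas 15.3, 15.4.) Side arcs are shorter than $\zeta|\Pi|$. If the degree is at least $\varepsilon$, the arc of $\Pi$ is at most $1+\kappa$ times as long as the opposite arc. Consequently, the degree to a straight section is less than $0.51$.

**(O3)** (Lemmas 15.1, 15.5, 19.5, Theorem 17.1.) An arc of a cell $\Pi$ is a *smooth* section of any subdiagram not containing $\Pi$. A section mapping to an arc of a circle $C$ is smooth if no cell maps onto $C$. Call $|\Pi|$, respectively $|C|$, the *size* of the section. Smooth sections are straight. A cell with degree at least $\varepsilon$ to a smooth section of size $R$, or to a cell of perimeter $R$, has perimeter less than $\zeta R$.

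**(O4)** (Corollary 17.1.) A diagram containing $\Pi$ has perimeter greater than $(1-\kappa^2)|\Pi|$.

**(O5)** (§14.2.) A side arc for $\Pi$ either has length zero or is $s'us''$. Here $u$ is an arc of a cell $\pi$ with degree at least $\varepsilon$ to $\Pi$, and $s',s''$ are side arcs for $\pi$.

**(O6)** (Theorem 16.2, in the form stated in [GGO].) If some cell has degree at least $\varepsilon$ to a section, then some cell has a contiguity subdiagram to that section of degree at least $\varepsilon$ which contains no cells.

**(O7)** (Lemmas 18.3, 18.5, Theorem 19.5.) A nontrivial element that has finite order modulo the relators with periods of length at most $i$ is conjugate to a power of one of those periods. Nontrivial conjugate elements $h,h'$ have a conjugator of length at most $|h|+|h'|$. Centralizers of nontrivial elements are cyclic, hence finite.

Arcs of a circle $C$ of length at most $|C|/2$ are straight in the Cayley graph. Indeed, take a diagram between such an arc and a geodesic. Apply (O4) if a cell maps onto $C$, and (O3) otherwise.

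**Lemma 2.1.** *If $h\ne1$, then $|g|\le9M(|h|+|g^{-1}hg|)$ for all $g\in H$.*

*Proof.* Apply (O4) to a diagram for $h^M$. By (O7), $h=uA^ju^{-1}$ with $|A|\le2|h|$, $0<j<M$ and $|u|\le3M|h|$. The centralizer of $h$ is $u\langle A\rangle u^{-1}$, whose elements have length at most $8M|h|$. The element $g$ differs by one of them from a conjugator supplied by (O7). ∎

Consider a diagram with contour $t_1qt_2p$, where $q$ is straight, and fix a vertex $z\in q$. Let $\lambda\in\{\tau,\tau^3\}$. A path from $x\in q$ to $p$ is a *thin cut* if its length is at most $\lambda\,|q[x,z]|$.

**Lemma 2.2.** *If $t_1,t_2$ are thin cuts, one of the following holds.*

*(a) $z$ lies on $p$.*

*(b) Some cell has degree at least $1-22\lambda$ to $p$.*

*(c) Some cell $\Pi$ has degrees to $q$ and $p$ summing to at least $1-21\lambda$, its degree to $q$ is at least $\lambda$, and $d(z,p)\le3|\Pi|/\lambda$.*

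*Proof.* Pass to a subdiagram with the fewest cells that is bounded by thin cuts on the two sides of $z$. We may assume the cuts are geodesic in it. If it has no cells, then $z$ lies on $t_1\cup p\cup t_2$, and straightness and thinness give (a).

Otherwise take $\Pi$ from (O1), with contiguity subdiagrams $\Gamma_1,\Gamma_q,\Gamma_2,\Gamma_p$, some possibly absent. Let $x_i$ be the endpoint of $t_i$ on $q$, and put $D_i=|q[x_i,z]|$.

Suppose $\Gamma_1$ has degree at least $10\lambda$. Then $|t_1|\ge5\lambda|\Pi|$, so $D_1\ge5|\Pi|$. The subdiagram $\Gamma_2$ is absent, since otherwise $D_1+D_2\le(1+\kappa)(\lambda D_1+\lambda D_2+|\Pi|)$. Similarly, if $\Gamma_q$ is present, its arc on $q$ lies within $D_1/2$ of $x_1$. At least one of $\Gamma_q,\Gamma_p$ is present, by (O2).

The union of $\Pi$ and its contiguity subdiagrams is bounded, on the side facing $t_2$, by a path $u$ of length at most $\kappa|\Pi|$.

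- If both $\Gamma_q$ and $\Gamma_p$ are present, $u$ is a thin cut.
- If only $\Gamma_p$ is present, replacing the end of $t_1$ by $u$ shortens $t_1$ and keeps $x_1$ fixed.
- If only $\Gamma_q$ is present, $u$ replaces an initial part of $t_1$ of length $a\ge|\Pi|/3$, and $x_1$ moves by at most $2a$. The new cut is still thin.

Each case contradicts minimality. Hence $\Gamma_1$ and $\Gamma_2$ have degree less than $10\lambda$.

If the degree of $\Gamma_q$ is less than $\lambda$, we have (b). Otherwise $\Gamma_p$ is also present, and from either end of the arc of $\Gamma_q$ on $q$ there is a cut along $\Pi$ of length at most $2|\Pi|$. By minimality, that arc comes within $2|\Pi|/\lambda$ of $z$. This gives (c). ∎

If $q$ is smooth of size $R$, then by (O3) both (a) and (c) give
$$d(z,p)\le\kappa R.\tag{1}$$

**Lemma 2.3.** *Let $\Gamma$ be a contiguity subdiagram of $\Pi$ to $p$. Suppose no cell of $\Gamma$ has degree at least $1-22\tau$ to $p$, as is the case when $p$ is straight. Then the arc of $\Pi$ lies within $\kappa|\Pi|$ of the opposite arc.*

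*Proof.* For vertices at least $\zeta|\Pi|/\tau$ from both ends of the arc, apply Lemma 2.2 and (1) inside $\Gamma$. For the other vertices use the side arcs. ∎

A path *shadows* a circle $C$ if it passes within $2\kappa|C|$ of both endpoints of some arc of $C$ of length $\mu|C|$.

**Lemma 2.4.** *The number of circles of length at least $\eta|w|$ shadowed by a path $w$ is bounded in terms of $\eta$.*

*Proof.* These circles have length at most $2|w|/\mu$. If there are too many, pigeonholing gives distinct circles with $|C|\le|C'|\le(1+\kappa)|C|$ whose shadowed arcs $q,q'$ have corresponding endpoints within $6\kappa|C|$.

Take a diagram between $q$ and $q'$. By (O4) its cells have perimeter less than $|C|/2$. Attach a cell $\Pi'$ for $C'$ along $q'$ and reduce; this does not affect $\Pi'$. We obtain a diagram with contour $qp$, in which $q$ is smooth and $|p|\le(1-\mu/2)|C'|$. Pass to a subdiagram of this form that contains $\Pi'$ and has $p$ shortest. By (O4), no loop of length at most $|p|+\mu|C'|/4$ encloses $\Pi'$.

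Apply Lemma 2.2 at the midpoint $z$ of $q$, with $\lambda=\tau^3$ and trivial cuts. In case (b) the cell is not $\Pi'$, because $p$ is too short. So it gives a shortcut of $p$ of length at most $23\tau^3|C'|$. If $\Pi'$ is in the part cut off, it is enclosed by too short a loop. Otherwise $p$ was not shortest.

In cases (a) and (c), a path of length at most $\kappa|C|$ from $z$ to $p$ splits the diagram. Since $q$ is straight, both parts have perimeter at most $|p|+3\kappa|C|$. One of them contains $\Pi'$, a contradiction. ∎

**Lemma 2.5.** *Given $\eta>0$ and a circle $C$, there is a set of circles of length at most $|C|$, of cardinality bounded in terms of $\eta$, such that every straight path shadowing $C$ passes within $\eta|C|$ of one of them.*

*Proof.* Suppose a straight path $p$ shadows a circle $C'$ and $d(p,C')>\eta|C|$. Apply Lemma 2.2 with $\lambda=\tau^3$ at the midpoint of the shadowed arc. Case (c) must hold, and both degrees exceed $1/3$ because both sections are straight. By Lemma 2.3 and (O4), the cell gives a circle $C''$ shadowed by both $p$ and $C'$, with
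$$\tau^3\eta|C|/3\le|C''|\le|C'|/2.$$
Starting from $C$, this process stops after boundedly many steps. By Lemma 2.4, applied to the path $C'$, there are boundedly many possibilities at each step. ∎

## 3. Short loops in the asymptotic cone

Fix a nonprincipal ultrafilter $\omega$ on the positive even integers $K$, and scales $n=n_K\to\infty$. Let $X$ be the corresponding asymptotic cone of $H$, based at $1$. Let $\widehat H$ be the subgroup of the ultrapower consisting of sequences of length $O(n)$. It acts on $X$, and by Lemma 2.1 a nontrivial element fixes at most one point.

A *circle in $X$* is a nondegenerate limit of circles of length $O(n)$, with its limiting parametrization and its rotation $a\in\widehat H$. Lengths $|C|$ and $|C\cap Y|$ refer to this parametrization. They agree with metric length up to a factor $1+\kappa$.

A path whose length exceeds the distance between its endpoints by $o(n)$ can be made straight by changes of total length $o(n)$: repeatedly replace a subpath violating straightness by a geodesic. In particular, every geodesic of $X$ is a limit of straight paths.

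A geodesic segment $q$ in $X$ is:

- *$\lambda$-free* if no circle $C$ has an arc of length $\lambda|C|$ inside the $\kappa|C|$-neighbourhood of $q$;
- *generic* if it is $3\mu$-free and $hq\cap q$ is finite for all $1\ne h\in\widehat H$;
- *rigid* if it is $\tau$-free and $|C\cap q|\le20|C|/M$ for every circle $C$.

These properties pass to translates and subsegments.

**Lemma 3.1.** *A generic segment meets each circle $C$ in measure at most $|C|/M$. A geodesic made of at most $20$ generic segments is rigid.*

*Proof.* The $M$ rotates of the intersection are disjoint up to finite sets. This proves the first claim and the measure bound in the second.

Suppose an arc of length $\tau|C|$ lies within $\kappa|C|$ of the geodesic. For each junction of segments, remove a subarc of length $7\kappa|C|$ containing all points within $3\kappa|C|$ of that junction. Each remaining component is close to a single segment, and one has length at least $3\mu|C|$. This contradicts genericity. ∎

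The next lemma quantifies the cost of avoiding a rigid segment.

**Lemma 3.2.** *Let $q$ be rigid, let $Y\subset q$ be a finite union of segments, and let $p$ be a unit-speed path with the same endpoints as $q$. There are at most countably many circles $C_i$ and numbers $\ell_i\ge(1-O(\tau))|C_i|$ with the following properties.*

*(i) $|Y|\le(\text{time spent by }p\text{ in }Y)+\sum_i\big(|C_i\cap Y|+\tau|C_i|/M\big)$.*

*(ii) $\sum\ell_i\le(1+O(\tau))|p|$, and each $C_i$ lies within $O(\tau)|p|$ of $p$.*

*(iii) $\sum\ell_i$ is at most $O(\tau)|p|$ plus the time spent by $p$ within $(\frac12+O(\tau))\max\ell_i$ of $Y$.*

*Proof.* Approximate $q$ by straight paths $q_K$, and $Y$ by subsets $Y_K\subset q_K$. Approximate $p$, with its parametrization, by paths $p_K$ having the same endpoints as $q_K$.

Suppose that in a diagram between the current path and $q_K$, some cell has degree at least $1-22\tau$ to the current path. Choose such a contiguity subdiagram with the fewest cells, and let $C_i$ be the circle of its cell. Replace its arc $p_i$ on the path by the shortcut $t_i$ formed by the two side arcs and the remaining arc of $C_i$. Then
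$$|t_i|\le23\tau|C_i|,\qquad |p_i|\ge(1-23\tau)|C_i|,$$
and $C_i$ lies within $O(\tau)|C_i|$ of $p_i$ by Lemma 2.3. Repeat while possible. Counting lengths gives
$$\sum|p_i|\le(1+O(\tau))|p_K|,\qquad\sum|t_i|\le O(\tau)|p_K|.\tag{2}$$

Apply Lemma 2.2, with $\lambda=\tau$, to the final path $p_K'$ and any vertex of $q_K$. Case (b) is impossible. In case (c) the cell has perimeter $o(n)$, by Lemma 2.3 and $\tau$-freeness. So the limit of $p'_K$ contains $q$.

Order the steps by decreasing $|p_i|$ and take limits. Retain those with $\ell_i=\lim|p_i|/n>0$. For $\delta>0$, put $\chi=\max\{0,1-d(\cdot,Y_K)/(\delta n)\}$. A step with $|p_i|\le\eta n$ increases the integral of $\chi$ along the path by at most $2\eta|t_i|/\delta$. Any step increases it by at most $\int_{t_i}\chi$. Let $K\to\omega$, then $\eta\to0$, then $\delta\to0$. Dominated convergence gives
$$|Y|\le(\text{time of }p\text{ in }Y)+\sum_i(\text{time of }t_i\text{ in }Y).$$
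Discard the indices that contribute zero.

By (O3) and (O5), $t_i$ consists of one arc of $C_i$ and, for each $j\ge1$, at most $2^j$ arcs of circles of length at most $\zeta^j|C_i|$. By rigidity, the latter arcs contribute at most $60\zeta|C_i|/M$ in total. This proves (i), and (2) proves (ii).

Each retained loop $p_it_i^{-1}$ meets $Y$, so it lies within $(\frac12+O(\tau))\ell_i$ of $Y$. The $p_i$ consist of edges of $p_K$ and edges of shortcuts, each removed at most once. Hence (2) also proves (iii). ∎

**Corollary 3.3.** *Let $q$ be rigid and put $\vartheta=21/M$. A path $p$ with the same endpoints as $q$ covers all of $q$ except a set of measure at most $\vartheta|p|$. A straight path with endpoints on $q$ lies in $q$. In particular, $q$ is the unique geodesic between its endpoints, and it meets each geodesic and each circle in a connected set.*

*Proof.* For the first claim, apply Lemma 3.2 to an embedded arc in $p$ with the same endpoints. An excursion of a straight path away from $q$ would violate the first claim for a subsegment of $q$. ∎

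**Lemma 3.4.** *Two rigid segments $q_1,q_2$ with a common endpoint $o$ and finite intersection form a geodesic.*

*Proof.* Let $p$ be a geodesic between the other endpoints. Let $z_i$ be the point of $p\cap q_i$ nearest to $o$, and put $\xi_i=d(o,z_i)$. Apply Corollary 3.3 to the two sides at $o$ of the triangle $oz_1z_2$. It gives $\xi_i\le2\vartheta(\xi_1+\xi_2)$ for $i=1,2$. Hence $o\in p$. ∎

**Lemma 3.5.** *Let $\gamma$ be a loop with $|\gamma|\le(1+O(\tau))|C|$, and suppose $C$ lies within $O(\tau)|C|$ of $\gamma$. Let $a$ be the rotation of $C$, and let $v\subset C$ be a rigid segment with $|C|/(30M)\le|v|\le|C|/M$.*

*(i) $\gamma$ contains at least $99\%$ of each $a^jv$.*

*(ii) Suppose the middle halves of $v$ and $av$ lie on one geodesic, along which $a$ shifts the first onto the second by a distance $\delta$. Then $|\gamma|\ge M\delta$. If equality holds, $\gamma$ is a concatenation of geodesics $[z_j,z_{j+1}]$, $j\in\mathbb Z/M$, with $z_j$ in the middle half of $a^jv$.*

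*Proof.* Choose $c_1,c_2\in C$ on the two sides of $a^jv$, at a large absolute multiple of $\tau|C|$ from it, and choose $c_3$ antipodal to it. Choose $g_i\in\gamma$ within $O(\tau)|C|$ of $c_i$. The two arcs of $\gamma$ from $g_3$ to $g_1$ and $g_2$ each have length at least $(\frac12-O(\tau))|C|$. So the third arc has length $O(\tau)|C|$. Extend it by the geodesics $[g_i,c_i]$, which miss $a^jv$, and then along $C$ to the ends of $a^jv$. Corollary 3.3 gives (i).

For (ii), put $P=|C|/M\ge\delta$, and choose $z_j\in\gamma\cap a^jv$ within $P/100$ of the midpoint. Follow $\gamma$ through these $M$ points. A step between nonconsecutive indices has length at least $1.9P$. For a run of $k$ steps between consecutive indices, the distances telescope to at least $k\delta-P/50$. For the full cyclic tour they sum to exactly $M\delta$. Both assertions follow. ∎

The first closing criterion detects the exponent.

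**Proposition 3.6.** *Let $N\le M$, and let $\gamma:\mathbb R/N\ell\,\mathbb Z\to X$ be injective. Suppose its two halves $q^+,q^-$ starting at $o=\gamma(0)$ are unit-speed geodesics, and that $\sigma=\gamma|_{[0,\ell]}\subset q^+$ is generic. Then $N=M$, and there is $a\in\widehat H$ with $\gamma(t+\ell)=a\gamma(t)$ for all $t$.*

*Proof.* Rescale so that $\ell=1$. Apply Lemma 3.2 to $Y=q=\sigma$ and the rest of $\gamma$. Part (i) and Lemma 3.1 give $\sum\ell_i\ge(1-O(\tau))M$. The loop spends time at most $2R+2$ within distance $R$ of $\sigma$. So by (iii), $\max\ell_i\ge(1-O(\tau))M$, and by (ii) the other $\ell_i$ sum to $O(\tau)M$.

Using (i) again, we find a circle $C$ of length $(1\pm O(\tau))M$, lying within $O(\tau)M$ of $\gamma$, such that $v=C\cap\sigma$ is a segment of length at least $1-O(\tau)$. Let $a$ be its rotation in the direction of $\sigma$, and put $m=\sigma(1/2)$.

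The geodesic $q^-$ misses $av$. Otherwise $q^-$, an arc of $C$ and the initial part of $\sigma$ would give a path of length less than $5$ joining the ends of $v$ and avoiding its interior. This contradicts Corollary 3.3. Similarly, $q^+$ meets $a^{-1}v$ in a finite set. By Lemma 3.5(i), $q^+$ contains the middle half of $av$, and $q^-$ contains that of $a^{-1}v$. Since short arcs of $C$ are straight, $q^+$ traverses $av$ forwards. Lemma 3.5(ii) now gives
$$N\ge M\,d(m,am).\tag{3}$$

Let $b$ be the first point of $q^+\cap a\sigma$. By genericity it does not precede $\sigma(1)$. Put $\xi=d(ao,b)$ and $e=d(\sigma(1),b)$. Then $d(m,am)=1-\xi+e$. So (3) gives $e\le\xi$, and hence $d(\sigma(1),ao)\le2\xi$.

The part of $aq^-$ from $ao$ to $m$ meets $\sigma[\frac12,1]$ in a segment $[m,b']$. Put $\xi'=d(b',\sigma(1))$, so that $d(ao,b')\le2\xi+\xi'$. Compare the segment $[b',\sigma(1)]$ with the path that follows $aq^-$ from $b'$ to $ao$, and then a geodesic to $\sigma(1)$. Corollary 3.3 gives $\xi'-2\xi\le\vartheta(4\xi+\xi')$. Thus $\xi'\le3\xi$.

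Now follow $aq^-$ from $ao$ to $b'$, and then $q^+$ to $b$. This path has length at most $9\xi$, and it meets $[ao,b]\subset a\sigma$ only at the endpoints. Therefore $\xi\le9\vartheta\xi$, and $\xi=e=0$.

It follows that $ao=\sigma(1)$, that $N=M$, and that equality holds in (3). The geodesic $\sigma\cup a\sigma$ is rigid by Lemmas 3.4 and 3.1. By Lemma 3.5(ii) and uniqueness of geodesics, $\gamma$ is the concatenation of the $a^j\sigma$. ∎

Now suppose we are given generic unit segments $\sigma_0,\dots,\sigma_{20}$ that are *independent*: $h\sigma_i\cap\sigma_j$ is finite for all $h$ and all $i\ne j$. A *tile of type $i$* is a translate of $\sigma_i$, and its *sign* records the direction in which it is traversed. A *chain* is a concatenation of at most $20$ tiles with adjacent types distinct.

Every chain is a rigid geodesic. Indeed, by induction, a new tile overlapping the preceding geodesic in an infinite set would have to equal its last tile. So Lemmas 3.4 and 3.1 apply.

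**Proposition 3.7.** *Let $q:[0,\ell+k]\to X$ be a chain, where $1\le k<\ell$ are integers, and suppose $hq(t)=q(t+\ell)$ for $0\le t\le k$. Assume:*

- *some tile of $q[k,\ell]$ has a type occurring only once in $q$;*
- *there is a union $Y$ of at least $\ell+1$ tiles of $q$ in which two tiles have the same type and sign only if their positions differ by $\ell$.*

*Then every injective $1$-Lipschitz loop $\gamma:\mathbb R/M\ell\,\mathbb Z\to X$ extending $q$ satisfies $\gamma(t+\ell)=h\gamma(t)$ for all $t$.*

*Proof.* Apply Lemma 3.2 to $q$, $Y$ and the rest of $\gamma$. Since $\ell\le19$, it gives a circle $C$ within $O(\tau)|\gamma|$ of $\gamma$ such that $|C\cap Y|>1.04|C|/M$. Its rotation $a$, taken in the direction of $q$, shifts the segment $I=C\cap q$ along itself by some distance $\delta$.

Two rotates of $C\cap Y$ overlap in positive measure. Hence a nontrivial power of $a$ carries a tile of $Y$ to another, preserving the sign. By hypothesis this power is $h^{\pm1}$. Therefore $I\supset q[k,\ell]$, $|I|>\ell$, and $h=a^j$ with $\ell=j\delta$.

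If $j\ge2$, every point of $I$ is moved within $I$ by $a$ or $a^{-1}$. This is impossible for the tile of unique type. So $h=a$ and $\delta=\ell$.

The segment $I$ contains $v$ and $av$ for some $v$ of length $|C|/(30M)$. Since $|\gamma|\le M\ell\le|C|$, equality holds in Lemma 3.5(ii). The resulting geodesics lie in the rigid segments $h^iq$, which proves the claim. ∎

## 4. A maximally stretched ball

This section concerns the source group $G$. Let $S$ be its basis, and fix distinct $b,c\in S$.

**Lemma 4.1.** *Let $g$ be an element of a free Burnside group of exponent $N$, and let $\mathcal F$ be a nonempty set of its preimages in the free group. Suppose that whenever a reduced word $W_1U^{1000}W_2$ lies in $\mathcal F$, so does the element $W_1U^{1000-N}W_2$. Then $\mathcal F$ contains every geodesic word for $g$.*

*Proof.* Let $p$ be such a word. Choose a reduced word $W\in\mathcal F$ and a diagram for $Wp^{-1}$ of least type, comparing numbers of cells from the highest rank downwards. This diagram is reduced. If it has a cell, then (O1), (O2) and (O6) give a cell sharing at least $1000$ periods with $W$. Removing that cell contradicts minimality. So $W=p$. ∎

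### Closed graphs

Our alphabets consist of finitely many *ordinary* letters and the *hats* $\hat s$, for $s\in S\cup\{1\}$. Graphs are connected, labelled and folded, so a word can be read from a vertex in at most one way. Their hat edges form disjoint stars. Distances count only ordinary edges.

A graph is *$k$-closed* if:

- every closed path is labelled by a product of $N$th powers in the free group;
- whenever $V^k$ can be read from a vertex $v$, for any word $V$, reduced or not, $V^N$ labels a closed path at $v$.

To check that $V^N$ closes, we may pass to a cyclic shift of $V$. It suffices to find an automorphism of order dividing $N$, of a subgraph containing the path $V$, which sends $v$ to $vV$. In each construction below, the first condition is immediate.

*Trees.* A tree in which every reduced path uses each letter fewer than $k$ times is $k$-closed, because $V$ must be freely trivial.

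*Necklaces.* Let $E$ be $k$-closed with $k\ge2$, and let $x,y$ be vertices. Take copies $E^i$, $i\in\mathbb Z/N$. Join $y^i$ to $x^{i+1}$ by a path labelled by a fixed nonempty word $T$ of distinct new letters. The result is $k$-closed: either $V$ stays in one copy, or it contains a new letter, and then a rotation sends $v$ to $vV$. Similarly, we may add a pendant edge with a new label.

The copy $E^0$ is isometrically embedded in the necklace. Given $o\in E^0$, choose $|T|$ large and of suitable parity. Then the $T$-path opposite $E^0$ contains a vertex $z$ for which the two routes from $o$ have equal length. Both $x^0$ and $y^0$ lie on geodesics from $o$ to $z$. Iterating gives:

> **(M)** Given a vertex $o$ and a finite set $Z$ in a $k$-closed graph, the graph embeds isometrically in a $k$-closed graph having a vertex $z$ such that each point of $Z$ lies on a geodesic from $o$ to $z$.

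*Substitution.* Let $E$ have two terminal vertices of degree one, whose edges carry ordinary labels used nowhere else. For a graph $Z$, form $Z[E]$ by replacing each ordinary edge labelled $a$ with a copy of $E$, renaming its ordinary letters $a'$ as $(a,a')$.

If $Z$ is $k$-closed and $E$ is $(k+1)$-closed, then $Z[E]$ is $(k+1)$-closed. Indeed, a path $V^{k+1}$ with no terminal letters stays in one copy of $E$ or in one hat star. Otherwise a cyclic shift of $V$ begins and ends at vertices of $Z$. Its $k$th power projects to a $k$th power in $Z$, where an excursion returning to its start is recorded as a backtrack. The $N$th power closes in $Z$, and hence in $Z[E]$.

**Lemma 4.2.** *For every alphabet and arbitrarily large $\ell$, there is a homomorphism $\theta$ from the free group on that alphabet to $F(S)$ with the following properties. Ordinary letters map to words of length $\ell$, and $\theta(\hat s)=bcbc\,s$. For every $30$-closed graph, the map to $G$ induced by $\theta$ and a base vertex satisfies*
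$$d_G(\theta v,\theta v')\ge\tfrac\ell2\,d(v,v').$$

*Proof.* Choose positive words of length $\ell$ with no tenth powers, such that no word of length $\ell/10$ occurs twice in the whole list. For example, use $\prod_i b^{e_i}c^{7-e_i}$ with $e_i=2u_i-v_i$. Here $(u_i)$ is a square-free sequence in $\{1,2,3\}$ and the $v_i$ are independent random bits. A union bound gives the condition on occurrences for large $\ell$.

A reduced path in a hat star is empty or is labelled $\hat s^{\pm1}$, $\hat s_1^{-1}\hat s_2$, $\hat s_1\hat s_2^{-1}$ or $(\hat s_1\hat s_2)^{\pm1}$. In all our graphs the edges of a star point all inwards or all outwards, and we include this in the meaning of "star". So the last form does not occur. The other words have distinct $\theta$-images, of length at most $10$.

Let $w$ be a reduced path. Freely reducing $\theta(w)$ cancels at most $\ell/10+10$ letters from each end of the image of an ordinary letter. The reduced word therefore consists of *cores* of length at least $3\ell/4$, one for each ordinary letter, separated by at most $10$ letters.

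Suppose this reduced word is $W_1U^{1000}W_2$ with $U$ nonempty. Since cores contain no tenth powers, $|U|\ge\ell/100$. Shift a core lying inside $U^{999}$ by $|U|$. It overlaps some core in at least $\ell/10$ letters, so the two copies of $\theta(a)^{\pm1}$ align exactly. The same holds for the inverse shift. Thus the shift preserves the sequence of ordinary letters and the intervening hat words.

Allowing for end effects, $w=w_1V^{30}w_2$ with $\theta(w_1Vw_1^{-1})=W_1UW_1^{-1}$. By closedness, $w_1V^{-N}w_1^{-1}w$ is a path with the same endpoints as $w$. So Lemma 4.1 applies to the $\theta$-images of all paths from $v$ to $v'$. A geodesic word is one of these images, and counting its cores gives the bound. ∎

### The starting graph

Fix a large even $K$, and let
$$\mathcal A_0=\{a_{i,j,e}:0\le i\le20,\ 1\le j\le K,\ e\in\{0,1\}\}.$$
For $s\in S\cup\{1\}$, let $\Omega_s$ be the Cayley graph of the free Burnside group of exponent $N$ on $\mathcal A_0\cup\{u\}$, with each $u$-edge subdivided and relabelled $t\,\hat s\,t'$. Here $t,t'$ are ordinary letters.

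These graphs share a *base*: the Cayley graph of the retract $\langle\mathcal A_0\rangle$, together with its incident $t$-edges and $t'$-edges. Glue them along the base to form $\Omega$, with origin $o$.

**Lemma 4.3.** *The graph $\Omega$ is $3$-closed. Let $P$ be a word of even length read between group vertices of some $\Omega_s$, in which no ordinary letter occurs twice with either sign. Then both halves of the loop $P^N$ at $o$ are geodesic in $\Omega$.*

*Proof.* If $V$ involves at most one hat letter, its path lies in one $\Omega_s$, and the Burnside group supplies the required automorphism. Otherwise, between two successive hats with different labels, the path lies in the base. A cyclic shift of $V$ then joins two base vertices in the same $\langle\mathcal A_0\rangle$-orbit. This group acts on $\Omega$, so again we have an automorphism.

For the second claim, delete all hats. The cycle labelled by the resulting $N$th power is a necklace. By Lemma 4.1, applied over $\mathcal A_0\cup\{t,t'\}$, every geodesic word between two of its vertices can be read in that cycle. A shorter path in $\Omega$ would contradict this. ∎

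**Proposition 4.4.** *Let $f:G\to H$ be an $L$-embedding. There are $x_0\in G$, a number $\nu\ge1$ bounded above independently of $f$, and a homomorphism $\rho$ from the free group on the alphabet of $\Omega$ to $G$, with $\rho(\hat s)=bcbc\,s$, such that:*

*(P1) For every $x\in G$, and every word $W$ with $k$ ordinary letters and no three consecutive hats,*
$$d\big(f(x),f(x\rho(W))\big)\le k\nu+(k+1)\nu/K.$$

*(P2) For every $z\in\Omega$ with $d(o,z)\le5NK$,*
$$d\big(f(x_0),f(x_0\rho(z))\big)\ge(d(o,z)-1)\nu.$$

*(P3) For every $x\in G$ and all vertices $v,v'$ of any $25$-closed graph over this alphabet,*
$$d\big(f(x\rho(v)),f(x\rho(v'))\big)\ge c_0\nu\,d(v,v'),\qquad c_0=1/(12L^2).$$

*Proof.* Apply (M) to the ball of radius $5NK$ in $\Omega$, and attach pendant edges at $o$ and $z$. Call the result $E$. Let $\mathcal A$ be its set of ordinary letters, and let $\Lambda\ge K$ be the distance between its terminals.

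Let $E_0$ be a single edge, and put $E_{j+1}=E[E_j]$. These graphs are $4$-closed, their ordinary alphabets are $\mathcal A^j$, and their terminals are at distance $\Lambda^j$. Choose $J$ with
$$\Big(1-\frac1{10\Lambda}\Big)^J<\frac1{12L^2}.$$
Apply Lemma 4.2 to the alphabet of $E_J$, with $\ell\ge1000L^2\Lambda$.

For $\pi\in\mathcal A^{J-j}$, let $g_\pi\in G$ be the value of a path between the terminals of the copy of $E_j$ whose letters have prefix $\pi$. Then $\ell\Lambda^j/2\le|g_\pi|\le2\ell\Lambda^j$. Put
$$\lambda_j=\Lambda^{-j}\max_{\pi\in\mathcal A^{J-j}}\ \max_{x\in G}d\big(f(x),f(xg_\pi)\big).$$
All $\lambda_j$ lie in $[\ell/(4L),3L\ell]$. So for some $j<J$,
$$\lambda_{j+1}\ge\Big(1-\frac1{10\Lambda}\Big)\lambda_j.$$
Choose $\pi$ and $x_*$ attaining $\lambda_{j+1}$. Set $\nu=\Lambda^j\lambda_j$, and $\rho(a)=g_{\pi a}$ for $a\in\mathcal A$.

At every point of $G$, an ordinary letter moves $f$ by at most $\nu$. A word of at most two hats moves it by at most $11L\le\nu/(10\Lambda)$. This gives (P1). Lemma 4.2, applied after substituting $E_j$, gives (P3).

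Place $E$ with its initial terminal at $x_*$, and let $x_0$ be the position of $o$. The images of the terminals are at distance at least $(\Lambda-0.1)\nu$. Each $z$ in (P2) lies after $o$ on a geodesic between the terminals. Subtracting the upper bounds for the parts before $o$ and after $z$ gives (P2). ∎

## 5. Random words

Let $f_K:G\to H$ be any sequence of $L$-embeddings. Apply Proposition 4.4 for each $K$, and form the cone $X$ with $n=K\nu$. We usually suppress the index $K$.

Let $\mathbb F$ be the free group on $d_1,\dots,d_{20}$ and the letters $d_{0,s}$, $s\in S\cup\{1\}$. The first subscript of a generator or its inverse is its *type*. For bits $e_{ij}$, to be chosen depending on $K$, substitute
$$d_i\mapsto\prod_{j=1}^{K}a_{i,j,e_{ij}},\qquad d_{0,s}\mapsto\Big(\prod_{j=1}^{K-2}a_{0,j,e_{0j}}\Big)\,t\,\hat s\,t'.$$
Composing with $\rho$ gives a homomorphism $\mathbb F\to G$, also denoted $\rho$. It is surjective, because
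$$\rho(d_{0,1}^{-1}d_{0,s})=\rho(t')^{-1}s\,\rho(t').\tag{4}$$

A word in $\mathbb F$ is *simple* if its letters have distinct types. A word is *admissible* if it has length at most $20$, cyclically adjacent letters have distinct types, and some type occurs exactly once. Single letters also count as admissible.

Let $\mathcal T$ be the Cayley tree of $\mathbb F$. Take any sequences $x\in G$ and $y\in H$ with $d(f(x),y)=O(n)$. The formula $W\mapsto y^{-1}f(x\rho(W))$, extended along edges using prefixes of the substituted words, defines a *limit map* $F:\mathcal T\to X$. By (P1) it is $1$-Lipschitz. Moreover:

> **(L)** If $P$ is admissible, a limit map sends any line labelled $\cdots PPP\cdots$ around an injective loop parametrized by $\mathbb R/N|P|\mathbb Z$.

Indeed, after substitution, the cycle $P^N$ is a necklace made from a segment in which each letter occurs at most $20$ times. It is therefore $21$-closed, and (P3) applies.

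Let $F_0$ be the limit map for $(x,y)=(x_0,f(x_0))$. For a simple word $P$ with $|P|\le5$, Lemma 4.3 and (P2) show that $F_0$ maps both halves of the loop $P^N$ at $1$ to unit-speed geodesics.

**Lemma 5.1.** *The bits can be chosen so that $F_0([1,P])$ is generic for every simple $P$ with $|P|\le5$.*

*Proof.* Choose the bits independently and uniformly. The data $x_0,\rho,\nu$ do not depend on them. Fix $P$. Its possible substitutions form a rooted tree, which is $3$-closed. Put $\psi(z)=f(x_0\rho(z))$ on this tree, and join images of adjacent vertices by geodesics.

By (P1) and (P2), $\psi$ multiplies distances along each branch by $\nu$, with error at most $20\nu$. By (P3), it multiplies all distances by at least $c_0\nu$. Consequently:

> $(*)$ Condition on the branch up to depth $i$, and fix a set of diameter at most $c_0\epsilon n$. The probability that the branch has a vertex of depth at least $i+2\epsilon K$ mapping into this set is at most $2^{3-\epsilon K}$.

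Indeed, all such vertices have the same ancestor at depth $i+\epsilon K$. We now show that two events have probability tending to zero, for each fixed $\epsilon>0$.

*First event:* some circle with $|C|\ge\epsilon n$ has an arc of length $3\mu|C|$ within $2\kappa|C|$ of the image of the branch.

Divide the arc into thirds. The branch passes the four division points in monotone order, since the arc is straight and the branch is almost geodesic. So for some $i$, the part up to depth $i$ shadows $C$, and so does the part beyond depth $i+\mu\epsilon K/2$.

Given the first part, Lemma 2.4 leaves boundedly many choices for $C$. Straighten the second part, moving it by $o(n)$. By Lemma 2.5, for any fixed $\eta>0$, it has a vertex in one of boundedly many sets of diameter $\eta n$. These sets depend only on the first part. For small $\eta$, $(*)$ and a union bound over $i$ apply.

*Second event:* there are $h\ne1$ and six vertices $u_1,u_2,u_3,v_1,v_2,v_3$ of the branch, pairwise at least $\epsilon K$ apart, with $d(h\psi u_j,\psi v_j)\le\eta n$ for $j=1,2,3$. Here $\eta>0$ is small in terms of $\epsilon$, $L$ and $M$.

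After inverting $h$ and renumbering if necessary, $v_3$ is the deepest vertex. Fix the depths of the other five, and condition on the branch up to the deepest of them. By Lemma 2.1, the vertices $u_1,u_2,v_1,v_2$ determine $h$. Hence $\psi v_3$ lies in a prescribed ball of radius $\eta n$. Apply $(*)$ and a union bound over $O(K^5)$ choices of depths.

There are finitely many $P$. By diagonalization, choose the bits so that, for each $\epsilon=1,\frac12,\frac13,\dots$, neither event occurs once $K$ is large. Avoiding the first events gives $3\mu$-freeness. If a limiting segment met a nontrivial translate of itself in an infinite set, we could find six distinct points as in the second event, because a nontrivial element has at most one fixed point. So the segments are generic. ∎

## 6. Proof of Theorem A

Fix the bits from Lemma 5.1.

### Step 1. The exponent and the model map

Apply Proposition 3.6 to $F_0$. It gives $N=M$. It also gives, for every nonempty simple $P$ with $|P|\le5$, an element $h_P\in\widehat H$ such that
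$$F_0(Pz)=h_PF_0(z)\quad\text{on the $P$-line through }1.\tag{5}$$

For a letter $d$ we have $h_{d^{-1}}=h_d^{-1}$. Define $\phi:\mathbb F\to\widehat H$ by $\phi(d)=h_d$. By (5), there is a $\phi$-equivariant map $\Phi:\mathcal T\to X$ agreeing with $F_0$ on all edges at $1$.

Let $\sigma_i$ be the image of a positive edge of type $i$ at $1$. For $i=0$ it does not depend on $s$. If $i\ne j$, the image of a positive word of types $i,j$ is generic, and by (5) it consists of $\sigma_i$ followed by a translate of $\sigma_j$. So the $\sigma_i$ are independent, and $\Phi$ maps edges to tiles.

By (L), Proposition 3.7 now applies to limit maps along admissible lines. We call the subpath giving the chain $q$ a *window*.

### Step 2. Agreement near the origin

We show that $F_0=\Phi$ on every simple path of length at most $5$ from $1$.

Call an edge $e$ *standard* if $F_0|_e=g_e\Phi|_e$ for some $g_e\in\widehat H$, which is then unique. A turn between standard edges $e,e'$ is *correct* if $g_e=g_{e'}$. All turns at $1$ are correct. If $F_0$ is equivariant under a translation of a line, that translation preserves standardness of edges and correctness of turns along the line.

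By (5), the last edge of a simple path $W$ with $|W|\le5$ is standard, since it is a translate of an edge at $1$. Likewise, its last turn is a translate of the middle turn of a simple path of length $2$ from $1$. So it suffices to treat such a path, labelled $uv$. Choose a letter $z$ of a third type, and consider three lines.

1. The line through $1$ with period $vu$ shows that the path $vuv$ is standard, and that its turn at the vertex $vu$ is correct.

2. On the line through $1$ with period $vz^{-1}v^{-1}u^{-1}$, take the window from $uvz$ to $vz^{-1}$. It reads $z^{-1}v^{-1}u^{-1}vz^{-1}$, and all its edges are standard. Its two tiles of the type of $v$ have opposite signs, so Proposition 3.7 applies with $Y=q$. Hence the path $vz^{-1}v^{-1}u^{-1}$ from $1$ is standard. Its turn at $vz^{-1}v^{-1}$ is correct if and only if the turn of $uv$ at $u$ is correct.

3. On the line through $v$ with period $uvz$, take the window from $vz^{-1}v^{-1}$ to $vuv$. It reads $vzuv$, and it is standard by the two previous items. Proposition 3.7 applies again. The resulting translation carries the turn at $vz^{-1}v^{-1}$ to the correct turn at $vu$.

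Thus the turn at $u$ is correct, as required.

### Step 3. Unique continuation

*If a limit map $F$ agrees with $\Phi$ on all simple paths of length at most $5$ from one vertex, then $F=\Phi$.*

We write the argument for the vertex $1$. First consider a word $W$ of length at most $10$ such that any four consecutive letters have distinct types, and deleting at most two letters makes it simple. We prove by induction that $F=\Phi$ on $[1,W]$.

We may assume $W=W'a$ with $|W'|\ge4$. Let $V$ be the last three letters of $W'$, and let $z$ be a letter whose type does not occur in $W$. On the line through $1$ with period $P=W'az$, take the window labelled $VazW'$, with $W'$ starting at $1$. We have $F=\Phi$ on this window: on $W'$ by induction, and on the rest because $(Vaz)^{-1}$ is simple of length $5$.

Delete at most two letters of $azW'$, outside the final $V$, so as to make it simple. The remaining tiles, together with those of the initial $V$, form a set $Y$ of at least $|P|+1$ tiles. Proposition 3.7 applies with $k=3$ and $h=\phi(P)$. So $F=\Phi$ on the whole line, which completes the induction.

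Now let $d$ be any letter, and let $U$ be any simple word of length $5$. Choose a simple word $Z=z_1z_2z_3$ whose types occur in neither $d$ nor $U$. The preceding claim applies to $dZU^{-1}z_1$. So on the line through $d$ with period $ZU^{-1}$, we have $F=\Phi$ on the window $ZU^{-1}z_1$. By Proposition 3.7, they agree on that line, which contains the path $U$ from $d$.

The hypothesis therefore passes to every neighbouring vertex, and $F=\Phi$. In particular, $F_0=\Phi$.

### Step 4. Approximate agreement implies agreement

Put $R=2N+5$.

*If a limit map satisfies $d(F(W),\Phi(W))\le1/10$ at all vertices with $|W|\le R$, then $F=\Phi$.*

Fix $W$ with $|W|\le5$, and a line through $W$ whose period is simple of length $2$. Both $F$ and $\Phi$ are $2N$-periodic along this line, since $N=M$. Let $z_j$, $j\in\mathbb Z/2N$, be the $F$-images of its vertices. Let $m_j$ be the midpoint of the $\Phi$-image of its $j$th edge.

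We have $d(z_j,z_{j+1})\le1$. By Corollary 3.3, a geodesic $[z_j,z_{j+1}]$ meets the $j$th tile in a segment of length at least $3/4$. So it contains $m_j$. Also $d(m_{j-1},m_j)=1$, because chains are geodesic. Therefore
$$2N\ \ge\ \sum_j\big(d(m_{j-1},z_j)+d(z_j,m_j)\big)\ \ge\ \sum_jd(m_{j-1},m_j)\ =\ 2N.$$
Hence each $z_j$ lies on the unique geodesic $[m_{j-1},m_j]$.

Do this for two lines through $W$ that use four distinct types. The two resulting geodesics meet only at $\Phi(W)$, so $F(W)=\Phi(W)$. Since $F$ is $1$-Lipschitz and tiles are unique geodesics, $F$ and $\Phi$ also agree on the edges of the ball of radius $5$. Now apply Step 3.

### Step 5. Return to the groups

Represent $\phi$ by homomorphisms $\phi_K:\mathbb F\to H$. Call a pair $(x,y)\in G\times H$ *good* at index $K$ if
$$d\big(f_K(x\rho(W)),\,y\phi_K(W)\big)\le n/10\quad\text{for all }|W|\le R.$$
Since $F_0=\Phi$, the pair $(x_0,y_0)$ with $y_0=f_K(x_0)$ is good for $\omega$-almost every $K$.

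For $\omega$-almost every $K$, goodness of any pair $(x,y)$ implies goodness of $(x\rho(d),y\phi_K(d))$ for every letter $d$. Otherwise a sequence of counterexamples would define a limit map contradicting Step 4.

Fix such a $K$. By induction on $|W|$,
$$d\big(f_K(x_0\rho(W)),\,y_0\phi_K(W)\big)\le n/10\quad\text{for all }W\in\mathbb F.\tag{6}$$
By (4), $\rho$ is onto $G$. By (6), $\phi_K(\ker\rho)$ is a finite normal subgroup of the infinite group $\phi_K(\mathbb F)$. Nontrivial elements have finite centralizers, so this subgroup is trivial. Thus $\phi_K$ descends to a homomorphism $\bar\phi:G\to H$.

By (6), $f_K$ is within $n/10$ of $x\mapsto y_0\bar\phi(x_0)^{-1}\bar\phi(x)$. The kernel of $\bar\phi$ is therefore finite, and hence trivial for the same reason.

Finally, $n=K\nu$ has an upper bound $D_K$ independent of $f_K$. If no uniform constant $D$ existed, we could choose each $f_K$ at distance greater than $D_K$ from every translate of an injective homomorphism. That contradicts what we have just proved. ∎

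## 7. Proof of Corollary B

**Lemma 7.1.** *Let $\phi,\psi:\Gamma\to H$ be homomorphisms at bounded distance, with infinite images. Then $\phi=\psi$.*

*Proof.* Under the action $h\mapsto\phi(g)h\psi(g)^{-1}$, the orbit of $1$ is finite. A finite-index subgroup $\Gamma_0$ fixes this orbit pointwise. So each element of the orbit centralizes the infinite group $\phi(\Gamma_0)$, and is trivial. ∎

**Part 1.** The map $x\mapsto c\phi(x)$ is at bounded distance from the homomorphism $x\mapsto c\phi(x)c^{-1}$. Apply Theorem A to a quasi-isometry and a quasi-inverse. By Lemma 7.1, the resulting homomorphisms are mutually inverse. The same lemma gives injectivity of $\operatorname{Aut}(H)\to\operatorname{QI}(H)$ and the statement about finite-index subgroups.

This argument also shows that if $B(r,M)$ is quasi-isometric to $H$, then it is isomorphic to $H$. Comparing abelianizations then gives $r=r'$.

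**Part 2.** The group $\Gamma$ quasi-acts on $H$ by uniform quasi-isometries $f_g$. By Theorem A and Part 1, each $f_g$ is uniformly close to a map $x\mapsto c_g\phi_g(x)$ with $\phi_g\in\operatorname{Aut}(H)$. The $\phi_g$ send generators to elements of uniformly bounded length, so they form a finite set. The map $g\mapsto c_g$ is close to an orbit map, so it is a quasi-isometry.

The homomorphism $\Gamma\to\operatorname{QI}(H)=\operatorname{Aut}(H)$ sends $g$ to $\operatorname{ad}(c_g)\phi_g$. Its kernel is finite, because $H$ has trivial centre. The preimage of $\operatorname{Inn}(H)$ has finite index. On that preimage the homomorphism is at bounded distance from $g\mapsto c_g$, so its image has finite index in $\operatorname{Inn}(H)$.

**Part 3.** We first note that, for $r\ge2$, every finite-index subgroup of $B(r,M)$ contains an element of order $M$. Indeed, Lemma 4.2, applied to a Cayley graph, embeds $B(m,M)$ in $B(r,M)$ for every $m$. For large $m$, two basis elements $a,a'$ lie in the same coset, and $a^{-1}a'$ has order $M$.

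Suppose $\Gamma=B(r,N)$ is quasi-isometric to $H$. Then $r\ge2$. By Part 2, some finite-index normal subgroup $\Gamma_0$ maps with finite kernel onto a finite-index subgroup of $H$. Hence $M$ divides $N$, and the set $\{g^M:g\in\Gamma_0\}$ is finite.

Assume $N\ne M$, and choose a prime $p$ with $pM\mid N$. Write $B=B(r,M)=F_r/\mathcal R$, and put
$$Q=F_r/\mathcal R^p[\mathcal R,\mathcal R].$$
This is a quotient of $\Gamma$. The kernel $V$ of $Q\to B$ is the infinite group of finitely supported mod-$p$ cycles in the Cayley graph of $B$, on which $B$ acts by translation.

Let $Q_0$ be the image of $\Gamma_0$. Choose $g\in Q_0$ whose image in $B$ has order $M$, and choose $0\ne v_0\in V\cap Q_0$. For $x\in B$, put $v=xv_0\in Q_0$. Then
$$(vg)^M=(v+gv+\dots+g^{M-1}v)\,g^M.$$
Centralizers of nontrivial elements of $B$ are finite. So for all but finitely many $x$, the $M$ summands have disjoint supports. The support of their sum then contains $x\operatorname{supp}v_0$, and these sums take infinitely many values. Thus $Q_0$ has infinitely many $M$th powers, a contradiction.

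Therefore $N=M$, and $r=r'$ by the proof of Part 1. ∎
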